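\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,fullpage}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\Frob}{Frob}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\NN}{\mathbf{N}}
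\newcommand{\Zp}{\ZZ_p}
\newcommand{\TT}{\mathbf{T}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\HIw}{\widetilde{H}^2_{\mathrm{Iw}}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\title{The integral cyclotomic main conjecture for Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a $p$-ordinary Hilbert modular form of parallel even weight and trivial character, over a totally real field $F$ in which $p$ is unramified. Under hypotheses on the residual representation, we show that the characteristic ideal of the cyclotomic Selmer group divides the $p$-adic $L$-function integrally, with constant quotient. When $[F:\QQ]$ is even we obtain the full Main Conjecture, including the equality of $\mu$-invariants.

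No Euler system is used. The upper bound for the Selmer group is deduced from Wan's lower bound, applied over a patched family of tamely ramified $p$-extensions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The setting}

Let $F$ be a totally real field. Let $\pi$ be the cuspidal automorphic representation of $\GL_2/F$ generated by a Hilbert newform of level $\fn$, parallel even weight $k\ge2$ and trivial character. Fix a prime $p$ coprime to $\fn$ and an isomorphism $\mathbf{C}\cong\overline{\QQ}_p$, and suppose that $\pi$ is ordinary at all primes above $p$. Let $\cO$ be the ring of integers of a large enough finite extension of $\QQ_p$, with uniformiser $\varpi$. We write $\rho:G_F\to\GL_{\cO}(T)$ for the Galois representation of $\pi$, twisted to have cyclotomic determinant.

Let $F_\infty/F$ be the cyclotomic $\Zp$-extension, $\Gamma$ its Galois group, and $\Lambda=\cO[[\Gamma]]$. On the algebraic side we have the degree two cohomology $\HIw(F_\infty,T)$ of the ordinary Selmer complex. On the analytic side we have the $p$-adic $L$-function $L_p(\pi)\in\Lambda$, normalised by the period $\Omega^+$ coming from integral Betti cohomology. A module which is not torsion is given characteristic ideal $0$.

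\begin{conjecture}[Iwasawa main conjecture]\label{conj}
We have $\Char_\Lambda\HIw(F_\infty,T)=(L_p(\pi))$.
\end{conjecture}

\subsection{Our results}

The following hypotheses are in force throughout the paper.
\begin{itemize}
\item[(U)] $p\ge7$, and $p$ is unramified in $F$.
\item[(BI)] $\bar\rho(G_F)$ contains a conjugate of $\SL_2(\mathbf{F}_p)$.
\item[(M)] $\bar\rho$ has a minimal modular lifting, in the sense of \cite[Definition 6.11]{Fuj}.
\end{itemize}
Condition (M) is a level-lowering statement which we inherit from \cite{Wan}. It does not require $\rho$ itself to be minimally ramified.

\begin{lettertheorem}[\S\ref{sect:proofA}]\label{thmA}
There is an integer $m\ge0$ such that
\[ \varpi^m\cdot\Char_\Lambda\HIw(F_\infty,T)=(L_p(\pi)) \]
as ideals of $\Lambda$. In particular, $\HIw(F_\infty,T)$ is torsion if and only if $L_p(\pi)\ne0$, and this always holds for $k>2$.
\end{lettertheorem}

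So the Kato divisibility holds integrally, over any totally real field. To determine $m$ we need a further condition, which also comes from \cite{Wan}:
\begin{itemize}
\item[(V)] There is no prime $\fq\mid\fn$ with $\Nm\fq\equiv-1\bmod p$ such that $\bar\rho|_{G_{F_\fq}}$ is absolutely irreducible.
\end{itemize}

\begin{lettertheorem}[\S\ref{sect:proofB}]\label{thmB}
Suppose also that $[F:\QQ]$ is even, that $p>k$, and that \textup{(V)} holds. Then Conjecture \ref{conj} is true:
\[ \Char_\Lambda\HIw(F_\infty,T)=(L_p(\pi))\quad\text{in }\Lambda. \]
\end{lettertheorem}

For $F=\QQ$, results of this kind are due to Kato \cite{Kat} and Skinner--Urban \cite{SU}; see \cite{BCS,Xu1,Xu2} for recent refinements. Hilbert modular forms with complex multiplication are studied in \cite{HO}. For general $F$, Wan \cite{Wan} bounds from below the Selmer group of $\pi$ over a CM quadratic extension.

Loeffler and Zerbes \cite{LZ} obtained the upper bound for real quadratic $F$, using an Euler system for $\mathrm{GSp}_4$. Their Theorem B proves Conjecture \ref{conj} for such $F$, assuming among other things that:
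\begin{itemize}
\item $p$ splits in $F$;
\item $\pi$ is not a twist of a base-change, and $\rho$ and its Galois conjugate have large joint image;
\item $\rho$ is minimally ramified;
\item the root number is $+1$ if $k=2$.
\end{itemize}
Theorem \ref{thmB} needs none of these four conditions, and it allows any even degree. (Condition (V) does not appear in their statement.)

Since no power of $p$ is lost in Theorem \ref{thmB}, it gives exact formulae for special values.

\begin{lettertheorem}[\S\ref{sect:ell}]\label{thmC}
In the situation of Theorem \ref{thmB}, suppose that $\pi$ corresponds to an elliptic curve $A/F$ with $L(A,1)\ne0$. Let $c_v$ be its Tamagawa numbers. Then
\[ \ord_p\frac{L(A,1)}{\Omega^+}=\ord_p\Big(\#\operatorname{Sel}_{p^\infty}(A/F)\cdot\prod_vc_v\Big). \]
\end{lettertheorem}

\noindent\emph{Remark}: In odd degree we do not prove that $m=0$ in general; see Remark \ref{rem:odd}. For $k=2$ we do not prove that $L_p(\pi)\ne0$. Nor do we treat non-parallel weights, non-trivial characters, or the other components of $\Gal(F(\mu_{p^\infty})/F)$, for which \cite[Theorem A]{LZ} gives one divisibility in the quadratic case.

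\subsection{Outline of the paper}

Wan's theorem stays valid over cyclic $p$-extensions ramified at suitable auxiliary primes. Patching these extensions (\S\ref{sect:patch}) turns both sides of the conjecture into power series in new ``tame'' variables. When those variables are set to zero, the two sides acquire the same Euler factors.

In \S\ref{sect:match} we show that Wan's divisibility forces the irreducible factors passing through these Euler factors to match. In \S\ref{sect:lead} we show that, for well-chosen primes, all the relevant factors on the algebraic side are of this kind. Together these give an upper bound over a CM field (\S\ref{sect:CM}), which controls a product of quadratic twists of $\pi$. A second choice of primes makes the twists coprime and separates them (\S\ref{sect:descent}). This step works at the prime $(\varpi)$ of $\Lambda$ as well as at the others, which is why the results are integral.

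Several ingredients have earlier sources. Base change is combined with Wan's theorem in \cite{Wan,BCS}. Ultraprimes are taken from Sweeting \cite{Swe}, and $L$-functions in tame variables were studied by Kriz and Nordentoft \cite{KN}. The choice of primes follows Mazur and Rubin \cite{MR}. Bockstein maps at tame primes also appear in \cite{Xu2} and the work cited there, where they are applied to Euler systems. The rigidity argument of \S\ref{sect:rigid} is in the spirit of Monsky \cite{Mon} and Hida \cite{Hid11}.

\section{Preliminaries I: Selmer complexes and $p$-adic $L$-functions}

We write $x\sim y$ if $x$ and $y$ differ by a unit, and $v$ for the $p$-adic valuation. We enlarge $\cO$ when convenient; this does not affect divisibility. All auxiliary quadratic characters of $F$ are unramified at $p\fn$, and are totally even or totally odd.

\subsection{Big Galois image}

\begin{lemma}\label{lem:image}
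Let $M\supset F$ be a finite Galois extension of $\QQ$ unramified at $p$, and let $M_\infty$ be generated by all $p$-power roots of elements of $M$. In a suitable basis, the image under $\rho$ of the second derived subgroup $G_M''$ contains $\SL_2(\Zp)$. Moreover, $\rho(G_{M_\infty})$ has no quotient of order $p$.
\end{lemma}

\begin{proof}
By Dickson's theorem the projective image of $\bar\rho$ is $\mathrm{PSL}_2$ or $\mathrm{PGL}_2$ of a finite field. Inertia at $p$ has non-trivial projective image, because $k-1$ is odd. So the normal subgroup $\bar\rho(G_M)$ still contains $\SL_2(\mathbf{F}_p)$. For $p\ge7$, a closed subgroup of $\GL_2(\cO)$ whose reduction has this property contains a conjugate of $\SL_2(\Zp)$ \cite{Man}. The latter group is perfect, which gives the first claim.

The group $\rho(G_{M_\infty})$ lies between $\SL_2(\Zp)$ and $\SL_2(\cO)$. Its reduction has no quotient of order $p$, again by Dickson's theorem. The graded pieces of its congruence filtration are sums of copies of $\mathfrak{sl}_2(\mathbf{F}_p)$, so they have no $\SL_2(\Zp)$-coinvariants. The second claim follows.
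\end{proof}

\subsection{Selmer complexes}

Let $E$ be a totally real or CM field, unramified at $p$, obtained from $F$ by a tower of cyclic extensions. Put $\Gamma_E=\Gamma$ if $E$ is totally real. If $E$ is CM, put $\Gamma_E=\Gamma\times\Gamma_E^-$, where $\Gamma^-_E\cong\Zp^{[E:\QQ]/2}$ is the Galois group of the anticyclotomic extension.

Let $Q$ be a finite set of primes of $E$ not dividing $p\fn$. Let $\chi:G_E\to G$ be a homomorphism to a finite abelian $p$-group, unramified outside $Q$. Put $R=\cO[[\Gamma_E\times G]]$ and $\TT=T\otimes R$, with $G_E$ acting on $R$ by the inverse of the tautological character.

For $\fp\mid p$ there is a rank one submodule $T^+_\fp\subset T$. The quotient $T^-_\fp$ is the twist by $\chi_{\mathrm{cyc}}^{1-k/2}$ of the unramified character sending Frobenius to the unit root $\alpha_\fp$. This is a Weil number of weight $k-1$, so it is not a root of unity.

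Consider the Selmer complex \cite{Nek06} of $\TT$ with the condition given by $T_\fp^+$ above $p$, the relaxed condition at $Q$, and the unramified condition elsewhere. It is perfect of Euler characteristic $0$. As $\bar\rho|_{G_E}$ is irreducible, it is represented by a complex $R^r\to R^r$ in degrees $1$ and $2$, with $r$ bounded in terms of $E$ and $\#Q$. Let $\cA_E(Q,\chi)\in R$ be the determinant of this map; it is defined up to a unit. When $Q$ and $G$ are trivial we write $\cA_E$ or $\cA_E(\pi)$. Thus $\cA_F$ generates $\Char_\Lambda\HIw(F_\infty,T)$.

\subsection{$p$-adic $L$-functions}

Consider the compactly supported middle cohomology of the Hilbert modular variety of level $\fn$, modulo torsion. The coefficients are the dual of the $\cO$-lattice of polynomials of weight $k$, normalised to have trivial central character. Let $\phi^\pm$ generate the $\pi$-eigenline on which all the signs at infinity are $\pm$. Comparing $\phi^\pm$ with the class of the normalised newform defines the period $\Omega^\pm$, into which we absorb the archimedean factor of the central $L$-value.

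Put $\tilde\alpha_\fp=\alpha_\fp\Nm\fp^{1-k/2}$. For a finite-order character $\psi$ unramified at $\fp$, let
\[ e_\fp(\psi)=(1-\psi(\fp)/\tilde\alpha_\fp)(1-\psi(\fp)^{-1}/\tilde\alpha_\fp). \]
If $\psi_\fp$ has conductor $\fp^c$ with $c\ge1$, let $e_\fp(\psi)$ be $\tilde\alpha_\fp^{-c}$ times the local Gauss sum.

\begin{proposition}\label{prop:L}
There is a non-zero constant $\Omega_E$, independent of $(Q,\chi)$, and there are elements $\cL_E(Q,\chi)\in R$ such that
\[ \psi(\cL_E(Q,\chi))=\psi(u)\prod_{\fp\mid p}e_\fp(\psi)\cdot\frac{L^Q(\pi_E\otimes\psi^{-1},\frac12)}{\Omega_E} \]
for all finite-order characters $\psi$ of $\Gamma_E\times G$. Here $u$ is a unit of $R\otimes\cO'$ for a finite extension $\cO'$ of $\cO$.

For $E=F$ one can take the period of any non-zero integral eigenclass of sign $+$, and in particular $\Omega^+$. The same holds for a quadratic twist $\pi\otimes\nu$, with the period $\Omega^\pm$ of $\pi$ given by the parity of $\nu$.
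\end{proposition}

\begin{proof}
For trivial $Q$ and $G$ this is the modular symbol construction; see \cite{Dim13} for totally real fields and \cite{BW} for arbitrary number fields. It is linear in the ordinary eigenclass, and at every tame level it sends integral classes to integral measures.

In general, deplete the eigenclass at each $\fq\in Q$. Take the sum of its translates by $\left(\begin{smallmatrix}1&x/\varpi_\fq\\0&1\end{smallmatrix}\right)$, for $x\in(\cO_E/\fq)^\times$, weighted by $[\chi_\fq(x)]^{-1}$, and twist by $\chi^{-1}\circ\det$. These operations give an integral ordinary class with coefficients in $\cO[G]$. Its Kirillov function at $\fq$ is the characteristic function of the units, multiplied by a Gauss sum in the group ring. This Gauss sum is $-1$ modulo the maximal ideal, so it is a unit. Applying the construction to the new class gives $\cL_E(Q,\chi)$; compare \cite[\S3.2]{LZ}. The twist by $\nu$ is handled in the same way, since its Gauss sum is a $p$-adic unit.
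\end{proof}

We set $L_p(\pi)=\cL_F$, with period $\Omega^+$. These measures also interpolate the non-central critical values. If $k>2$, some of those values lie in the region of absolute convergence, and so $L_p(\pi)\ne0$.

\begin{lemma}\label{lem:formal}
Let $\mathcal{Z}$ denote either $\cA$ or $\cL$. The following hold up to units.
\begin{enumerate}[(i)]
\item $\mathcal{Z}_E(Q,\chi)$ is compatible with homomorphisms $G\to G'$.
\item Adding a prime $\fq$ to $Q$ multiplies it by the Euler factor $\det(1-\Nm\fq^{-1}\Frob_\fq\mid\TT)$.
\item Let $E'/E$ be either multiquadratic and split at $Q$, or cyclic of $p$-power degree and unramified outside $Q$. The image of $\mathcal{Z}_{E'}(Q,\chi)$ in $R$ is the product of the twists of $\mathcal{Z}_E(Q,\chi)$ by the characters of $\Gal(E'/E)$. For $\cL$ this holds up to the ratio of the periods, which is independent of $(Q,\chi)$.
\end{enumerate}
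\end{lemma}

\begin{proof}
For $\cA$, use base change for Selmer complexes, the triangle comparing the unramified and relaxed conditions, and Shapiro's lemma. For $\cL$, use the interpolation formula and the inductivity of $L$-factors and $\varepsilon$-factors.
\end{proof}

\section{Preliminaries II: Lower bounds for Selmer groups}

\subsection{Wan's theorem}

\begin{definition}
Let $F_1$ be a totally real field as in the previous section, with $F_1/F$ unramified at $p\fn$. A CM quadratic extension $K/F_1$ is \emph{admissible} for $\pi$ if:
\begin{itemize}
\item $[F_1:\QQ]$ is even, and \textup{(V)} holds over $F_1$;
\item every prime of $F_1$ dividing $p\fn\operatorname{disc}(F_1/\QQ)$ splits in $K$;
\item some finite prime of $F_1$ ramifies in $K$.
\end{itemize}
\end{definition}

Let $\Omega^{\mathrm{can}}_{F_1}$ be Hida's canonical period of $\pi_{F_1}$: the Petersson norm of the newform divided by its congruence number, with archimedean factors absorbed as before.

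\begin{theorem}[Wan]\label{thm:wan}
If $K/F_1$ is admissible, then $\cL_K$ divides $\cA_K$ in $\cO[[\Gamma_K]][1/p]$. If $p>k$ and $\cL_K$ is normalised by the period $\Omega^{\mathrm{can}}_{F_1}$, the divisibility holds in $\cO[[\Gamma_K]]$.
\end{theorem}

\begin{proof}
This is \cite[Theorems 3 and 101]{Wan}; see also \cite[\S3]{BCS} and \cite[\S13.3]{LZ}. The irreducibility hypotheses there follow from Lemma \ref{lem:image}, and $\bar\rho$ is $p$-distinguished because $k$ is even. A minimal lifting over $F_1$ is obtained by base change from (M). Fujiwara's exceptional local case is excluded by (V).

The $p$-adic $L$-function of \cite[Theorem 82]{Wan} interpolates the same critical values as $\cL_K$. The dual Selmer group of \emph{op.cit.}\ differs from the $H^2$ of our complex by pseudo-null local terms.
\end{proof}

Our standing hypotheses are stable under the quadratic twists we allow, so the theorem applies to these twists too.

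\begin{corollary}\label{cor:wan}
Let $K/F_1$ be admissible. Let $Q$ be a finite set of primes of $F_1$, prime to $p\fn$, whose residue characteristics split completely in $K$. Let $\chi:G_{F_1}\to G$ be unramified outside $Q$, and let $\varphi$ be a character of $G$ with $\varphi^{p^n}=1$. Then
\[ \prod_{j\in\ZZ/p^n}\varphi^j(\cL_K(Q,\chi))\ \Big|\ \prod_{j\in\ZZ/p^n}\varphi^j(\cA_K(Q,\chi))\quad\text{in }\cO[[\Gamma_K]][1/p]. \]
\end{corollary}

\begin{proof}
Let $F'/F_1$ be cut out by $\varphi\circ\chi$. It has $p$-power degree and is unramified outside $Q$, so $KF'/F'$ is admissible. Apply Theorem \ref{thm:wan} to it, multiply by the Euler factors above $Q$, and use Lemma \ref{lem:formal}(iii).
\end{proof}

\subsection{Non-vanishing in weight two}

Theorem \ref{thm:wan} says nothing if $\cA_K=0$, so we need the following.

\begin{proposition}\label{prop:torsion}
If $k=2$ and $K/F_1$ is admissible, then $\cA_K\ne0$. This remains true if the components of $\pi$ above $p$ are allowed to be ramified nearly ordinary principal series.
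\end{proposition}

\begin{proof}
The degree of $F_1$ is even and the primes dividing the level split in $K$. So we are in the definite case of \cite[Theorem 1.4]{CV}. Applied to the trivial character of the torsion subgroup of the ring class group, that theorem gives a finite-order character $\psi$ of $\Gamma^-_K$ with $L(\pi_K\otimes\psi,\frac12)\ne0$.

By \cite[Theorem A]{Nek12}, the corresponding Bloch--Kato Selmer group is then zero, provided that some $g\in G_{F_1}\setminus G_K$ acts on $T$ with eigenvalues $\lambda_1,\lambda_2$ such that $\lambda_1^2=1\ne\lambda_2^2$. The Lie algebra of $\rho(G_{F_1})$ is reductive, contains $\mathfrak{sl}_2$, and has trace equal to $\QQ_p$. So $\rho(G_{F_1})$ contains a scalar $1\ne x\in1+p\Zp$, and hence $\operatorname{diag}(1,x^2)$. Multiplying if necessary by an inertia element at a prime ramified in $K/F_1$, we obtain $g$.

By purity there is no exceptional zero, so the Selmer complex computes the Bloch--Kato group at $\psi$. Hence $\cA_K$ does not vanish at that point.
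\end{proof}

\section{Patching}\label{sect:patch}

\subsection{Ultraprimes}

Fix a totally real field $E$ as above, and finitely many CM fields $K$ which are multiquadratic over $E$. Fix $M$ as in Lemma \ref{lem:image}, containing these fields and trivialising all quadratic characters in use. Limits are taken along a fixed non-principal ultrafilter on $\NN$, so that every sequence in a profinite set converges.

Let $M_n\subset M_\infty$ be generated over $M$ by the $p^n$-th roots of all $x\in M^\times$ whose ideal is a $p^n$-th power. It is finite and Galois over $\QQ$. Suppose that the residue characteristic of a prime $\ell_n$ of $E$ splits completely in $M_n$. Then a surjection $(\cO_E/\ell_n)^\times\to\ZZ/p^n$ kills every unit id\`ele which is a principal id\`ele times a $p^n$-th power. By class field theory there is therefore a character $\chi_{\ell,n}:G_E\to\ZZ/p^n$ which is totally ramified at $\ell_n$ and unramified elsewhere.

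\begin{definition}
An \emph{ultraprime} $\ell$ of $E$ is a sequence of such primes $\ell_n$, prime to all levels in use, with choices of characters $\chi_{\ell,n}$ and of Frobenius elements $\sigma_\ell=(\sigma_{\ell,n})$. We require that $\lim\sigma_{\ell,n}\in\Gamma^-_K$ be non-trivial for each $K$.
\end{definition}

Let $Q$ be a finite set of ultraprimes, whose components are pairwise distinct for almost all $n$. Put $G_Q=\Zp^Q$ and write $\cO[[G_Q]]=\cO[[Y_\ell:\ell\in Q]]$. At level $n$ we have a set of primes $Q_n$ and a character $\chi_n:G_E\to G_Q/p^n$. Define
\[ \cA_K(Q)=\lim\cA_K(Q_n,\chi_n),\qquad\cL_K(Q)=\lim\cL_K(Q_n,\chi_n)\qquad\text{in }\cO[[\Gamma_K\times G_Q]], \]
and similarly with $E$ in place of $K$. Lemma \ref{lem:formal} passes to the limit. Over $K$, the Euler factor of an ultraprime is non-zero modulo $\varpi$ and the $Y_\ell$, because its Frobenius is non-trivial in $\Gamma_K$.

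The Selmer complexes have free models of bounded rank. So they too have limits, as do the localisation maps, exact triangles and duality pairings between them. The group $\GG=G_E^{\NN}$ acts on the limit of the modules $\TT$.

\subsection{Frobenius elements}

\begin{lemma}\label{lem:frob}
Let $\tau\in\SL_2(\Zp)$ and $y\in G_Q$. There exists $\sigma\in G_{M_\infty}^{\NN}$ which acts on $T$ as $\tau$, has image $y$ in $G_Q$, and is non-trivial in each $\Gamma_K^-$. If there is only one field $K$, the image of $\sigma$ in $\Gamma^-_K$ can be any non-trivial element of a fixed open subgroup.
\end{lemma}

\begin{proof}
The group $G_M$ acts on $\Gal(M_\infty/M(\mu_{p^\infty}))$ by the cyclotomic character, which is non-trivial modulo $p$. Hence $G_{M_\infty}$ and $G_{M(\mu_{p^\infty})}$ have the same image in $\prod_K\Gamma_K\times G_Q/p^n$. This image contains $G_Q/p^n$, which is generated by inertia at $Q_n$. It projects onto an open subgroup of each $\Gamma_K^-$. By Lemma \ref{lem:image}, $G_{M_\infty}\cap\ker\rho$ has the same image again, and $\tau\in\rho(G_{M_\infty})$.
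\end{proof}

By Chebotarev's theorem, such a $\sigma$ can be approximated as closely as we like, in each component, by the Frobenius of an ultraprime outside any given finite set. We shall use $\tau=-1$ and
\[ \tau_c=\begin{pmatrix}1&1\\-c&1-c\end{pmatrix}\qquad(c\in p\Zp). \]
For a unit $x$ of an $\cO$-algebra, the cokernel of $x^{-1}\tau_c-1$ is cyclic, with annihilator $(x-1)^2+cx$.

\section{Leading terms of determinants}\label{sect:lead}

\subsection{Setup}

Fix $Q$. We treat two cases together. In the \emph{cyclotomic case}, $R=\cO[[\Gamma\times G_Q]]$ and $\TT=T\otimes\nu\otimes R$, with $\nu^2=1$. In the \emph{CM case}, $K/E$ is quadratic, $R=\cO[[\Gamma_K\times G_Q]]$, and $\TT$ is the induction of $T\otimes R$ from $K$ to $E$. Write $C(Q)$ for the patched Selmer complex and $\cA(Q)$ for its determinant.

Let $\fz$ be a prime of $R$, with residue field $\kappa$. Put
\[ V=\TT\otimes\kappa,\qquad S=H^1(C(Q)\otimes\kappa),\qquad S^*=H^2(C(Q)\otimes\kappa)^\vee. \]
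The spaces $S$ and $S^*$ have the same dimension $s$. By global duality, $S^*$ is the $H^1$ of the fibre of the dual Selmer complex. The maps from our free models to the complexes of Galois cochains have pointwise limits. So elements of $S$ and $S^*$ give cocycles on $\GG$, with values in $V$ and $V^*(1)$ respectively.

Put $\cN_0=G_M''\cap\ker\rho$ and $\cN=\cN_0^{\NN}$; this group acts trivially on $\TT$. Choose $\delta\in G_M''$ with $\rho(\delta)=-1$. Then $\delta$ is central modulo $\cN_0$. Comparing the values of a cocycle $c$ at $g\delta$ and at $\delta g$ gives
\begin{equation}\label{eq:sah}
2c(g)+(g-1)c(\delta)=c(g\delta g^{-1}\delta^{-1})\in c(\cN).
\end{equation}
The same identity holds at finite level. In particular, a cocycle which vanishes on $\cN_0$ is a coboundary.

\begin{lemma}\label{lem:visible}
There is an ideal $\fb_0\subseteq R$, whose image in $\Lambda$ has finite colength, with the following property. Let $\fb=\fb_0\prod_{\ell\in Q}(Y_\ell,P_\ell)$, where $P_\ell$ is the Euler factor at $\ell$. If $\fb\not\subseteq\fz$, then no non-zero element of $S$ or of $S^*$ vanishes on $\cN$.
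\end{lemma}

\begin{proof}
Work first at level $n$, with coefficients in any finite module over the level $n$ ring $R_n$. The kernel of the map from the $H^1$ of the Selmer complex, or of its dual, to Galois cohomology is a quotient of a sum of local terms. These are the $H^0$ of the cones of the local conditions, and they are annihilated as follows.
\begin{itemize}
\item At $\fp\mid p$, the term consists of invariants in a twist of $T^-_\fp$. It is killed by the scalars by which $g-1$ acts, for $g$ in the decomposition group. Take for $g$ an inertia element generating $\Gamma$, and a Frobenius element fixing $\mu_{p^\infty}$. The two scalars generate an ideal of finite colength in $\Lambda$, because $\alpha_\fp\ne1$.
\item At a prime $\fq$ dividing the level, the term arises from the finite torsion subgroup of the $H^1$ of inertia. It is killed by a fixed power of $p$, and by $[\Frob_\fq]^j-1$ for a fixed $j\ge1$.
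\item At $\ell_n$ the term is zero for the relaxed condition. For the dual, strict, condition it is killed by $Y_\ell$ and by the Euler factor.
\end{itemize}
Let $\fb_n$ be the product of these ideals. Taking limits of generators defines $\fb_0$ and $\fb$.

Let $\mathsf{M}_n$ be the $r\times r$ matrix of the free model, and $c_n$ the associated matrix-valued $1$-cochain. Let $X_n$ be the quotient of $R_n^r$ by the rows of $\mathsf{M}_n$ and the rows of all $c_n(g)$, for $g\in\cN_0$. A homomorphism from $X_n$ to a finite module is a Selmer class vanishing on $\cN_0$. By \eqref{eq:sah} it lies in the kernel just considered. So $\fb_nX_n=0$.

Modulo a fixed power of the maximal ideal, a bounded number of elements $g$ suffices to define $X_n$. So we may pass to the limit, and then apply Krull's intersection theorem. We find that $\fb R^r$ lies in the span of the rows of $\lim\mathsf{M}_n$ and of the $\lim c_n(g_n)$, for $(g_n)\in\cN$. Tensoring with $\kappa$ gives the result.
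\end{proof}

In the CM case, $\fb$ is contained in no prime of height one.

\subsection{Choice of primes}

Let $\sigma$ be as in Lemma \ref{lem:frob}. If $\ell\notin Q$ and $\sigma_\ell$ acts on $\TT$ as $\sigma$, evaluation at $\sigma_\ell$ gives localisation maps $S\to V/(\sigma-1)V$ and $S^*\to V^*/(\sigma-1)V^*$.

\begin{lemma}\label{lem:choice}
Suppose that $\fb\not\subseteq\fz$, that $V$ is irreducible, and that $V/(\sigma-1)V$ is a line. Then there are $s$ such ultraprimes, outside any given finite set, for which the total localisation maps on $S$ and on $S^*$ are both isomorphisms.

In the cyclotomic case, suppose that $\nu$ belongs to a finite set of quadratic characters, each ratio of which is ramified at a prime not dividing $p\fn$. Then we may also arrange that the localisation maps are zero for all the other characters in the set.
\end{lemma}

\begin{proof}
Let $\tilde D$ be the sum of the spaces $\Hom(S,V)\oplus\Hom(S^*,V^*(1))$ over the characters considered. Let $c:\GG\to\tilde D$ be the tautological cocycle, and $D=c(\cN)$. This is a $\GG$-stable subgroup. It is a $\Zp$-module, since we may raise the components of an element of $\cN$ to arbitrary integer powers. The inertia groups at the primes just mentioned act on the summands of $\tilde D$ by distinct quadratic characters. So $D$ is the direct sum of its projections $D_\nu$. By \eqref{eq:sah}, every element of $D$ is congruent modulo $(\sigma-1)\tilde D$ to $c(\sigma')$ for some $\sigma'\in\cN\sigma$.

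Let $x\in S$ and $x^*\in S^*$ be non-zero. By Lemma \ref{lem:visible} and irreducibility, the values of $x$ on $\cN$ span $V$. Hence the elements of $D_\nu$ sending $x$ into $(\sigma-1)V$ form a proper subgroup. The same is true for $x^*$. Choose an element of $D_\nu$ outside both subgroups, and an ultraprime approximating the corresponding $\sigma'$. Its localisation maps are non-zero on $x$ and $x^*$, and are zero for the other characters. Repeat this with $x$ and $x^*$ in the kernels of the maps chosen so far.
\end{proof}

\subsection{The leading term}

Let $Q'$ be a finite set of ultraprimes, disjoint from $Q$, whose Frobenius elements all act on $\TT$ as $\sigma$. Suppose that
\[ \TT_\fz/(\sigma-1)\TT_\fz\cong(R_\fz/P)^e\quad\text{with }0\ne P\in\fz. \]
For $\ell\in Q'$, let $H_\ell$ be the composite
\[ S\longrightarrow V/(\sigma-1)V\xrightarrow{\ P(\sigma-1)^{-1}\ }V^{\sigma=1}\longrightarrow(S^*)^\vee. \]
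The first map is localisation, and the last is the transpose of localisation. Let $R'$ be the localisation of $R[[Y_\ell:\ell\in Q']]$ at the prime generated by $\fz$ and the $Y_\ell$.

\begin{proposition}\label{prop:lead}
We have $\cA(Q\cup Q')=\Phi(P,(Y_\ell))$ for a homogeneous polynomial $\Phi$ of degree $e\cdot\#Q'$ over $R'$, whose reduction $\bar\Phi$ over $\kappa$ satisfies
\[ \bar\Phi(1,(Z_\ell))=u\cdot\det\Big(\sum_\ell u_\ell Z_\ell H_\ell\Big)+(\text{terms of degree}>s) \]
for some $u,u_\ell\in\kappa^\times$.
\end{proposition}

\begin{proof}
Setting $Y_\ell=0$ for all $\ell\in Q'$ gives an exact triangle
\[ C(Q)\to C(Q\cup Q')\otimes R\to\bigoplus_{\ell\in Q'}[\TT\xrightarrow{\sigma-1}\TT], \]
with the last complex in degrees $1$ and $2$. Over $R_\fz$, the first term is given by an $s\times s$ matrix $\mathsf{M}$ with entries in $\fz$. Each summand of the last is given by the scalar matrix $P$ of size $e$. The resulting model of the middle term lifts to a model of $C(Q\cup Q')$ over $R'$, with matrix
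\[ \begin{pmatrix}\mathsf{M}+O(Y)&\mathsf{B}+O(Y)\\ \sum_\ell Y_\ell\mathsf{C}_\ell+O(Y^2)&P+O(Y)\end{pmatrix}. \]

The reduction $\bar{\mathsf{B}}$ is the connecting map $\bigoplus V^{\sigma=1}\to(S^*)^\vee$. By global duality it is the transpose of localisation.

The reduction $\bar{\mathsf{C}}_\ell$ is the Bockstein map in the direction $Y_\ell$, followed by localisation to the local $H^2$ at $Q'$. The Bockstein map commutes with localisation, and locally it is cup product with $\chi_\ell$. The limit of the local complexes is the Koszul complex of Frobenius and a generator of tame inertia. So on unramified classes this cup product is zero at $\ell'\ne\ell$. At $\ell$ it is a non-zero multiple of the identity of $V/(\sigma-1)V$. Hence $\bar{\mathsf{B}}\bar{\mathsf{C}}_\ell=u_\ell H_\ell$.

Write each entry of the lower rows as a linear form in $P$ and the $Y_\ell$. Expanding the determinant gives $\Phi$, and
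\[ \bar\Phi(1,Z)=\det\begin{pmatrix}0&\bar{\mathsf{B}}\\ \sum Z_\ell\bar{\mathsf{C}}_\ell&1+O(Z)\end{pmatrix}. \]
This has the required form.
\end{proof}

\begin{lemma}\label{lem:link}
Let $0\ne P\in\fz$. Suppose that $A\in R[[Y]]$ equals $\Phi(P,Y)$, where $\Phi$ is a homogeneous polynomial over $R[[Y]]_{(\fz,Y)}$ with $\bar\Phi\ne0$. If $f\in(\fz,Y)$ divides $A$, then $f|_{Y=0}$ and $P$ have a common factor in $R_\fz$.
\end{lemma}

\begin{proof}
Otherwise $f,P,Y$ is a regular sequence in the local ring, so $P,Y$ is quasi-regular modulo $f$. Since $\Phi(P,Y)\equiv0\bmod f$, all coefficients of $\Phi$ then lie in $(f,P,Y)$. This contradicts $\bar\Phi\ne0$.
\end{proof}

\section{An axiomatic ``matching'' argument}\label{sect:match}

Corollary \ref{cor:wan} concerns only products over cyclic groups of characters, and it ignores powers of $p$. This section extracts an identity of power series from such information.

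\subsection{Setup}

Let $R=\cO[[W,X,U]]$, where $U=(U',U'')$ consists of two finite tuples of variables. We call $x=1+X$, the $1+U''_i$, and $1+Y$ the \emph{tame coordinates} of $R[[Y]]$. A \emph{tame character} substitutes $p$-power roots of unity for them. Let $\iota$ be the involution inverting the tame coordinates, and write $f^\natural=f\cdot\iota f$.

Fix $N,q\ge0$, and put $\theta_\pm=(1+W)^{p^N}x^{\pm1}-1$. Suppose that $\bA,\bL\in R[[Y]]$ satisfy
\[ \bA|_{Y=0}=(\theta_+\theta_-)^qa,\qquad\bL|_{Y=0}=(\theta_+\theta_-)^ql, \]
together with the following conditions.
\begin{enumerate}[(H1)]
\item Modulo $(\varpi,U)$ we have $a^\natural l^\natural=X^hr(W,X)$, where $r(W,0)$ has order of vanishing less than $p^N$.
\item For each $\xi\in\mu_{p^\infty}$, the series $a$ is non-zero at $x=\xi$, $U''=0$.
\item Let $\varphi$ be a tame character of order $p^n$, and let $I\subseteq\ZZ/p^n$. If $\prod_{j\in I}\varphi^j(\bL)$ is non-zero, then it divides $\prod_{j\in\ZZ/p^n}\varphi^j(\bA)$ after inverting $p$.
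\item $\bA$ and $\bL$ are power series in $Y'=(1+Y)^{p^{m_0}}-1$, where $p^{m_0}\ge2q$.
\end{enumerate}
Call a prime factor $f$ of $\bA^\natural$ or $\bL^\natural$ \emph{anchored} if $\theta_+$ divides $f|_{Y=0}$.

\begin{theorem}\label{thm:match}
The products of the anchored factors of $\bA^\natural$ and of $\bL^\natural$, taken with multiplicity, agree at $Y=0$ up to a unit.
\end{theorem}

Let $\cE$ be the completion of $\cO[[W]]_{(\varpi)}$. Then $\cE[[U,Y,\theta_+]]$ is the completion of $R[[Y]]$ at the prime $(\varpi,U,Y,\theta_+)$. By (H1), $\theta_-a^\natural l^\natural$ is a unit there, so the anchored factors are exactly those lying in this prime. The Weierstrass polynomials of $\bA^\natural$ and $\bL^\natural$ in $\theta_+$ have degree $2q$, and they are congruent to $\theta_+^{2q}$ modulo $Y'$. By the \emph{roots} of a series we mean the values of $z=1+\theta_+$ at the zeros of its Weierstrass polynomial.

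Let $\cU$ be the set of values $u=(u',u'')$ of $U$ such that $u'$ has entries in $\varpi\cO$, the $1+u_i''$ lie in $\mu_{p^\infty}$, and (H2) remains true at $U'=u'$. By (H1), only finitely many $\xi$ impose a condition on $u'$. So a power series which vanishes on $\cU$ is zero. Expanding in powers of $W$, we see that this is also true for series with coefficients in $\cE[\mu_{p^m}]$.

\subsection{Matching up to roots of unity}

\begin{lemma}\label{lem:roots}
Let $u\in\cU$ and $\eta\in\mu_{p^\infty}$. At $U=u$ and $1+Y=\eta$, the multisets of roots of $\bA^\natural$ and $\bL^\natural$ agree modulo $\mu_{p^\infty}$.
\end{lemma}

\begin{proof}
Let $\cO'=\cO[u'',\eta]$, with uniformiser $\varpi'$, and let $p^m$ kill $\eta$ and the $1+u_i''$. Let $A_j(W,x)$ be the specialisation of $\bA$ at $U'=u'$, $1+U''=(1+u'')^j$, $1+Y=\eta^j$. Let $A$ and $L$ in $\cO'[[W,X]]$ be the specialisations of $\bA^\natural$ and $\bL^\natural$ at $(u,\eta)$. Put
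\[ A^{(c)}(W,x)=\prod_{\xi\in\mu_{p^c}}A(W,\xi x), \]
and define $L^{(c)}$ in the same way.

We claim that, for $c$ large, every prime factor $f\in(\varpi',\theta_+)$ of $L$ satisfies $\ord_fL^{(c)}\le\ord_fA^{(c)}$. Granting this, each coset of $\mu_{p^c}$ contains at most as many roots of $L$ as of $A$. Both series have $2q$ roots, so the lemma follows.

Let $\zeta$ have order $p^n$, with $n$ large, and let $t_0$ be a zero of $\theta_+(W,\zeta)$. Then $v(t_0)=p^{-N}v(\zeta-1)$ and $v(f(t_0,\zeta))\ge v(\varpi')$. As $f$ is non-zero modulo $\varpi'$, the series $f(W,\zeta)$ has a bounded number of zeros, and the valuation of its content tends to $0$ as $n\to\infty$. Hence it has a zero $t$ with
\[ v(t-t_0)\ge\epsilon. \]
Here $0<\epsilon\le v(\varpi')$ depends only on $L$. Let $\epsilon_c=1/(p^c(p-1))$, and fix $c$ with $(2q+h+1)\epsilon_c<\epsilon$.

Suppose that the claim fails for $f$. Apply (H3) to the character $(\zeta,1+u'',\eta)$, with
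\[ I=\{j:j\equiv\pm1\bmod p^{n-c}\}, \]
and put $U'=u'$. The products over $I$ are $L^{(c)}(W,\zeta)$ and $A^{(c)}(W,\zeta)$. After cancelling powers of $f$, we see that $t$ is a zero of
\[ A'(W,\zeta)\prod_{j\notin I}A_j(W,\zeta^j), \]
where $A'$ is the prime-to-$f$ part of $A^{(c)}$. The coprime series $f$ and $A'$ have only finitely many common zeros. So for large $n$ we have $A_j(t,\zeta^j)=0$ for some $j\notin I$. We rule this out in two cases.

If $\zeta^j$ has order at most $p^c$, then $p^m\mid j$. By (H2), $A_j(W,\zeta^j)$ then belongs to a finite set of non-zero series independent of $n$. These cannot vanish at $t$, since $v(t)=v(t_0)$ tends to $0$.

If $\zeta^j$ has order greater than $p^c$, compare $A_j(t,\zeta^j)$ with the value of $(\theta_+\theta_-)^qa$ at $W=t_0$, $x=\zeta^j$, $U=0$. Their difference has valuation at least $\epsilon$. At this point $\theta_\pm=\zeta^{\pm j-1}-1$, which has valuation at most $\epsilon_c$ because $j\notin I$. Also $p^Nv(t_0)\le v(\zeta^j-1)\le\epsilon_c$, so by (H1) the value of $a$ has valuation at most $(h+1)\epsilon_c$. The total is less than $\epsilon$, and therefore $A_j(t,\zeta^j)\ne0$.
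\end{proof}

\subsection{Rigidity}\label{sect:rigid}

\begin{proof}[Proof of Theorem \ref{thm:match}]
Let $f$ be an anchored factor of $\bL^\natural$. We shall find $b\in\Zp$ such that the substitution $x\mapsto x(1+Y)^{-b}$ takes $f$ to a factor $f'$ of $\bA^\natural$. Then $f$ and $f'$ agree at $Y=0$. Moreover, the conclusion of Lemma \ref{lem:roots} still holds for $\bL^\natural/f$ and $\bA^\natural/f'$. So we can repeat the argument until no roots remain.

Let $\Psi(t)=\prod(t-z'/z)$, where $z$ runs over the roots of $f$ and $z'$ over those of $\bA^\natural$. This is a monic polynomial over $\cE[[U,Y]]$, and at $Y=0$ it is a power of $t-1$.

For $m>m_0$, let $\eta_m$ have order $p^m$. At $(u,\eta_m)$, every root $z$ satisfies
\[ v(z-1)\ge v(\eta_m^{p^{m_0}}-1)/2q\ge v(\eta_m-1). \]
So a root of unity which is a ratio of two roots is a power of $\eta_m$. By Lemma \ref{lem:roots} and the density of $\cU$, there is an integer $b_m$ such that $\Psi(\eta_m^{b_m})=0$ at $1+Y=\eta_m$, identically in $U$.

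Pass to a subsequence on which $b_m\to b\in\Zp$, and put $\xi_m=\eta_m^{b_m-b}$. Then $v(\xi_m-1)/v(\eta_m-1)\to\infty$. Write
\[ \Psi\big(t(1+Y)^b\big)\big|_{U=0}=\sum_i\psi_i(Y)(t-1)^i. \]
Let $i$ be least with $\psi_i\not\equiv0\bmod\varpi$, and let $h'$ be the Weierstrass degree of $\psi_i$. The sum vanishes at $t=\xi_m$, $1+Y=\eta_m$. If $m$ is large and $\xi_m\ne1$, its $i$-th term has smaller valuation than every later term. The earlier terms are divisible by $\varpi$. Therefore
\[ h'v(\eta_m-1)+i\,v(\xi_m-1)\ge v(\varpi). \]
It follows that the $\xi_m$ have bounded order, so some value $\xi$ occurs infinitely often. Then $\Psi(\xi(1+Y)^b)$ vanishes for infinitely many values of $Y$, and is zero. Putting $Y=0$ shows that $\xi=1$. Thus $f'$ and $\bA^\natural$ have a common root, and the prime $f'$ divides $\bA^\natural$.
\end{proof}

\section{Upper bounds over CM fields}\label{sect:CM}

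\subsection{The equivariant divisibility}

Let $\iota$ be the involution of $\cO[[\Gamma_K\times G_Q]]$ inverting $G_Q$, and again write $f^\natural=f\cdot\iota f$.

\begin{theorem}\label{thm:CM}
Let $K/F_1$ be admissible, with $\cA_K\ne0$. For every finite set $Q$ of ultraprimes of $F_1$,
\[ \cA_K(Q)^\natural\ \big|\ \cL_K(Q)^\natural\quad\text{in }\cO[[\Gamma_K\times G_Q]][1/p]. \]
\end{theorem}

\begin{proof}
We drop $K$ from the notation. The Euler factors are non-zero, so we are free to enlarge $Q$. In particular we assume $\#Q\ge2$.

\emph{Step 1: normalising $\cL$.} By Theorem \ref{thm:wan}, $\cL(Q)\ne0$. Enlarge $Q$ so that the exact power $\varpi^\mu$ dividing $\cL(Q)$ is as small as possible. The Euler factors are non-zero modulo $\varpi$, so $\varpi^\mu$ exactly divides $\cL(\tilde Q)$ for every $\tilde Q\supseteq Q$. We divide all these elements by $\varpi^\mu$.

\emph{Step 2: a tame line on which $\cA$ does not degenerate.} Choose $\sigma$ acting on $T$ as $\tau_0$, with image $w_0\ne1$ in $\Gamma_K^-$. Apply Lemma \ref{lem:choice} in the cyclotomic case, with the empty set in place of $Q$, at the prime $(\varpi)$. Do this for the trivial character and for the character of $K/F_1$. Let $Q_1$ be the union of the two resulting sets, chosen disjoint from $Q$.

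Now apply Proposition \ref{prop:lead} in the CM case, at the preimage of $(\varpi)$ in $\cO[[\Gamma_K]]$, with $e=2$ and $P=(w_0-1)^2$. Here $V$ is the sum of the two twists. The map $P(\sigma-1)^{-1}$ reduces to the adjugate of $\tau_0-1$, so each $H_\ell$ respects this decomposition. The determinant in the proposition is therefore a non-zero multiple of $\prod_{\ell\in Q_1}Z_\ell$.

Put $Y_\ell=X$ for all $\ell\in Q_1$. By Lemma \ref{lem:link}, no prime element of $\cO[[X]]$ other than $X$ divides the resulting series $\cA(Q_1)$. Neither does $X$, since $\cA_K\ne0$. So this series is non-zero modulo $\varpi$, and non-zero at $1+X=\xi$ for all $\xi\in\mu_{p^\infty}$.

Add $Q_1$ to $Q$. Put $R=\cO[[\Gamma_K\times G_Q]]$, $a=\cA(Q)$ and $l=\cL(Q)$. Let $\beta_0:G_Q\to\Zp$ be the sum of the coordinates in $Q_1$. The push-forward $\beta_{0*}a$ has the same two non-vanishing properties, because the Euler factors have them.

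These properties persist for $\beta:G_Q\to\Zp$ close to $\beta_0$. Indeed, the $X$-adic order of $\beta_*a$ modulo $\varpi$ stays bounded. So $\beta_*a$ can vanish only at $\xi$ of bounded order, and at those it agrees with $\beta_{0*}a$.

A non-zero element of the mod $\varpi$ Iwasawa algebra of $\Zp^r$ has non-zero image under a dense open set of homomorphisms to $\Zp$. So we can choose such a $\beta\ne0$, and then $\beta':\Gamma_K\to\Zp$ surjective on $\Gamma_K^-$, with $(\beta',\beta)_*(a^\natural l^\natural)$ non-zero modulo $\varpi$. Dividing $\beta$ by a power of $p$, we may assume that it is surjective.

\emph{Step 3: coordinates.} Take $\gamma\in\Gamma^-_K$ and $y\in G_Q$ such that $\beta'(\gamma)$ and $\beta(y)$ are units. Put $1+W=\gamma$ and $x=y$, and let $U',U''$ be coordinates on $\ker\beta'$ and $\ker\beta$. Then (H2) holds, and (H1) holds for all large $N$, uniformly in $(\gamma,y)$. Fix such an $N$, so large that Lemma \ref{lem:frob} applies to $w=\gamma^{p^N}$. We have $\theta_\pm=wy^{\pm1}-1$.

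We choose $(\gamma,y)$ so that:
\begin{enumerate}[(a)]
\item $a^\natural\notin(\varpi,\gamma-1,y-1)$;
\item $\theta_+$ lies in none of the finitely many height two primes containing $\fb$ or $\iota\fb$.
\end{enumerate}
Condition (a) is open and dense, since $\Gamma_K^-$ and $G_Q$ have rank at least $2$. So is (b), since the elements of $\Gamma_K^-\times G_Q$ congruent to $1$ modulo a height two prime form a closed subgroup of rank at most $2$.

Let $\sigma$ now act on $T$ as $\tau_0$ and have image $(w,y)$. Its Euler factor over $K$ is $(\theta_+\theta_-)^2$, up to a unit.

\emph{Step 4: anchoring.} Let $g$ be a prime factor of $a^\natural$. We must show that $\ord_ga^\natural\le\ord_gl^\natural$. By (a), $g$ is prime to $\theta_+\theta_-$. Let $\fz$ be a minimal prime over $(g,\theta_+)$; it has height two.

If $\fz$ contained $\varpi$, it would equal $(\varpi,\theta_+)$. If it contained $\theta_-$, it would be minimal over $(w-1,y-1)$. In both cases it would lie in $(\varpi,\gamma-1,y-1)$, contrary to (a). So the residue field of $\fz$ has characteristic $0$, and $\sigma$ has the eigenvalue $1$ on just one of the two summands of $V$ over $K$. Hence $V$ is irreducible and $V/(\sigma-1)V$ is a line. The same holds at $\iota\fz$.

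By (b), Lemma \ref{lem:choice} applies at $\fz$ and at $\iota\fz$. Let $Q'$ be the union of the two sets it gives. Proposition \ref{prop:lead} applies at these primes, with $e=1$ and with $P=\theta_+^2$ and $P=\theta_-^2$ respectively. In both cases the determinant is a non-zero polynomial in the $Z_\ell$. Choose integers $n_\ell$, all divisible by a large power of $p$, at which neither polynomial vanishes. Let $\bA$ and $\bL$ be the images of $\cA(Q\cup Q')$ and $\cL(Q\cup Q')$ under $1+Y_\ell\mapsto(1+Y)^{n_\ell}$, for $\ell\in Q'$.

Apply Lemma \ref{lem:link} to $\bA$ at $\fz$ and at $\iota\fz$. It shows that every prime factor of $\bA^\natural$ lying in $(\fz,Y)$ is anchored. This includes every factor whose value at $Y=0$ is divisible by $g$.

\emph{Step 5: matching.} Conditions (H1), (H2) and (H4) hold by construction, with $q=2\cdot\#Q'$. For (H3), Corollary \ref{cor:wan} gives the divisibility at each finite level. If the divisors have a non-zero limit, their $\mu$-invariants are bounded along the ultrafilter. The divisibilities then hold integrally after multiplying by a fixed power of $p$, and they pass to the limit by compactness.

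By Theorem \ref{thm:match}, the product of the anchored factors of $\bA^\natural$ divides $\bL^\natural$ at $Y=0$. By Step 4, this gives $\ord_ga^\natural\le\ord_gl^\natural$.
\end{proof}

\begin{remark}\label{rem:down}
If $F_1/F$ is quadratic and $K/F$ is biquadratic, the theorem also holds for sets of ultraprimes of $F$. Such an ultraprime splits into two ultraprimes of $F_1$, and we may choose their characters to have sum $\chi_{\ell,n}|_{G_{F_1}}$. It then suffices to push the divisibility forward along the sum map.
\end{remark}

\section{Descent to $F$}\label{sect:descent}

\subsection{Packets of twists}

If $[F:\QQ]$ is even and (V) holds, let $F_1=F$. Otherwise let $F_1/F$ be a totally real quadratic extension in which the primes violating (V) are inert and the other primes dividing $p\fn$ split. Let $K$ be the composite of $F_1$ with a CM quadratic extension of $F$, chosen so that $K/F_1$ is admissible. The \emph{packet} $\cP_0$ is the set of characters of $\Gal(K/F)$.

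For each $\nu\in\cP_0$, make the same construction for $\pi\otimes\nu$, obtaining a field $K_\nu$. The packet $\cP(\nu)$ is the set of products of $\nu$ with characters of $\Gal(K_\nu/F)$.

We take each of the quadratic fields chosen here to be ramified at a prime which does not divide $p\fn$ and is unramified in all the others. Then $\cP(\nu)\cap\cP_0=\{\nu\}$, and the union $\Xi$ of the packets satisfies the condition of Lemma \ref{lem:choice}. In this section we assume:
\begin{equation}\label{eq:tors}
\cA_K(\pi)\ne0,\qquad\cA_{K_\nu}(\pi\otimes\nu)\ne0\quad\text{for all }\nu\in\cP_0.
\end{equation}

For $\nu\in\Xi$ and a set $Q$ of ultraprimes of $F$, write $\cA_\nu(Q)$ and $\cL_\nu(Q)$ for the elements of $\Lambda[[G_Q]]$ attached to $\pi\otimes\nu$. For each packet, normalise the $L$-function over its CM field by the product of the periods of the $\cL_\nu$. Specialising Theorem \ref{thm:CM} and Remark \ref{rem:down} to $\Gamma$ gives, for each packet $\cP$,
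\begin{equation}\label{eq:packet}
\prod_{\nu\in\cP}\cL_\nu(Q)^\natural=J_\cP(Q)\prod_{\nu\in\cP}\cA_\nu(Q)^\natural,\qquad J_\cP(Q)\in\Lambda[[G_Q]][1/p].
\end{equation}
Here $J_\cP(Q)$ is, up to a unit, the specialisation of the quotient formed over the CM field. The Euler factors are non-zero there and cancel in this quotient. So the $J_\cP(Q)$ are compatible up to units as $Q$ shrinks. By Theorem \ref{thm:wan}, $J_\cP(\varnothing)$ is a unit of $\Lambda[1/p]$.

\subsection{Separating the twists}

\begin{proposition}\label{prop:descent}
Assume \eqref{eq:tors}. Then $\cL_F\sim\varpi^m\cA_F$ for some $m\ge0$, where $\cL_F$ may be formed from any non-zero integral eigenclass. If moreover $\cL_K$, normalised as above, divides $\cA_K$ in $\cO[[\Gamma_K]]$, then we may take $m=0$.
\end{proposition}

\begin{proof}
Let $\ell_0$ be an ultraprime whose Frobenius acts on $T$ as $-1$. Its Euler factors are units. Put $X=Y_{\ell_0}$ and
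\[ a_\nu=\cA_\nu(\{\ell_0\})^\natural,\qquad l_\nu=\cL_\nu(\{\ell_0\})^\natural,\qquad J_\cP=J_\cP(\{\ell_0\}). \]
At $X=0$ we have $a_1\sim\cA_F^2$ and $l_1\sim\cL_F^2$.

Fix a height one prime $\fq$ of $\Lambda$. Let $B$ be the completion of $\Lambda[[X]]$ at $\fz=(\fq,X)$, and put
\[ P=X^2+c(1+X). \]
If $\fq\ne(\varpi)$, take $c=0$. If $\fq=(\varpi)$, take $0\ne c\in p\Zp$ such that $P$ is prime to all the non-zero elements among the $a_\nu$, $l_\nu$ and $J_\cP$. This is possible because different values of $c$ give coprime elements. In both cases $P\in\fz$, and $P$ is prime to $p$ and to each $J_\cP$.

Let $\sigma$ act on $T$ as $\tau_c$ and have image $1+X$. We have $\fb\not\subseteq\fz$, so Lemma \ref{lem:choice} gives disjoint sets $Q_\nu$, one for each $\nu\in\Xi$. Let $Q'$ be their union and $Q=\{\ell_0\}\cup Q'$. Substitute $Y_\ell=PZ_\ell$ for $\ell\in Q'$, and set
\[ \mathbf{a}_\nu=P^{-2\#Q'}\cA_\nu(Q)^\natural,\qquad\mathbf{l}_\nu=P^{-2\#Q'}\cL_\nu(Q)^\natural,\qquad\mathbf{J}_\cP=J_\cP(Q). \]
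At $Z=0$ these become $a_\nu$, $l_\nu$ and $J_\cP$, up to units.

We have $\mathbf{l}_\nu\in B[[Z]][1/P]$. The involution $\iota$ multiplies $P$ and each $Y_\ell$ by a unit. So Proposition \ref{prop:lead} shows that $\mathbf{a}_\nu\in B[[Z]]$, and that modulo $\fm_B$ its term of lowest degree is a non-zero multiple of $\prod_{\ell\in Q_\nu}Z_\ell^2$. These monomials are pairwise coprime, and hence so are the $\mathbf{a}_\nu$.

Let $\nu\in\cP_0$, and let $f$ be a prime factor of $\mathbf{a}_\nu$. It is non-zero modulo $\fm_B$, so it does not divide $pP$. Nor does it divide any $\mathbf{J}_\cP$. To see this, let $B_1$ be the normalisation of the quotient of $B$ by a prime factor of $P$; it is a discrete valuation ring. The image in $B_1[[Z]]$ of a suitable $p^j\mathbf{J}_\cP$ is a non-zero constant. Any divisor of this constant which is non-zero modulo $\fm_{B_1}$ is a unit, whereas $f$ is not.

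Let $\nu'\in\cP_0$ be different from $\nu$. Then $\nu\notin\cP(\nu')$, so the relation \eqref{eq:packet} for $\cP(\nu')$ shows that $f\nmid\mathbf{l}_{\nu'}$. The relation for $\cP_0$ now gives $\ord_f\mathbf{l}_\nu=\ord_f\mathbf{a}_\nu$. Thus $\mathbf{l}_\nu/\mathbf{a}_\nu\in B[[Z]][1/P]$. Setting $Z=0$, we obtain elements $h_\nu\in B[1/P]$ with
\begin{equation}\label{eq:h}
l_\nu=h_\nu a_\nu\quad(\nu\in\cP_0),\qquad\prod_{\nu\in\cP_0}h_\nu\sim J_{\cP_0}.
\end{equation}

First take $\fq=(\varpi)$. Since $X\nmid P$, we may put $X=0$ in \eqref{eq:h}. There $J_{\cP_0}$ is non-zero, and hence so is $h_1$. So $\cL_F=0$ if and only if $\cA_F=0$, and in that case there is nothing more to prove. Assume that both are non-zero. Then $a_1$ is prime to $P$, so $h_1\in B$. Putting $X=0$ gives $\ord_\varpi\cA_F\le\ord_\varpi\cL_F$.

Next take $\fq\ne(\varpi)$. Then $J_{\cP_0}$ is a unit of $B$, so $h_1$ is a unit of $B[1/X]$. Neither $a_1$ nor $l_1$ is divisible by $X$, so $h_1\in B^\times$. Hence $\ord_\fq\cA_F=\ord_\fq\cL_F$. This proves the first assertion.

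For the second, return to $\fq=(\varpi)$. By \eqref{eq:h}, $J_{\cP_0}$ lies in $B[1/P]\cap B[1/p]=B$. By hypothesis its value at $X=0$ has integral inverse, so it is a unit of $B$. Then $h_1$ is a unit of $B[1/P]$. As $a_1$ and $l_1$ are prime to $P$, it is a unit of $B$, and $m=0$.
\end{proof}

\section{The Main Conjecture}

\subsection{Proof of Theorem \ref{thmA}}\label{sect:proofA}

By Proposition \ref{prop:descent}, it remains to verify \eqref{eq:tors}. For $k=2$ this is Proposition \ref{prop:torsion}. For $k>2$ it follows from Lemma \ref{lem:formal}(iii) and the next result, applied to each twist $\pi\otimes\nu$ with $\nu\in\Xi$.

\begin{proposition}
If $k>2$, then $\cA_F\ne0$.
\end{proposition}

\begin{proof}
Let $\mathbf{I}$ be the normalisation of the branch through $\pi$ of the parallel-weight Hida family \cite{Hid88,Wil}. Since $\bar\rho$ is irreducible and $p$-distinguished, the self-dual twist of its Galois representation is free over $\mathbf{I}$, with a free ordinary filtration. The Selmer complexes relaxed at the primes dividing the levels have determinants over $\mathbf{I}$, and these commute with specialisation. At an arithmetic point they differ from the elements $\cA$ by non-zero Euler factors.

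The fields defining our packets are admissible throughout the family. By Proposition \ref{prop:torsion}, the determinants over these fields are non-zero at a point of weight $2$ with wildly ramified nebentypus. Hence \eqref{eq:tors} holds at all but finitely many arithmetic points. We can therefore choose points $\pi_i$ tending to $\pi$, of weights $k_i>2$ with $k_i\equiv k\bmod2(p-1)$ and of level prime to $p$, to which Proposition \ref{prop:descent} applies.

Over a small affinoid disc around the weight of $\pi$, the corresponding eigenspace in overconvergent cohomology is free of rank one. A generator specialises to a non-zero multiple of the $p$-stabilisation of $\phi^+$, and the $p$-adic $L$-functions of its specialisations vary analytically \cite{BDJ,BH}. After scaling by a power of $p$, this generator comes from a class with values in integral distributions, so its specialisations are integral. Let $\cL_i$ be the resulting $p$-adic $L$-function of $\pi_i$. Proposition \ref{prop:descent} gives $\cA_F(\pi_i)\mid\cL_i$ in $\Lambda$.

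Choose a finite-order character $\psi$ of $\Gamma$ at which $L_p(\pi)$ and the Euler factors at $\fn$ are non-zero. Then $v(\psi(\cL_i))$ is bounded for large $i$, and hence so is $v(\psi(\cA_F(\pi_i)))$. The same is true of the Euler factors of $\pi_i$ at $\fn$, which converge to those of $\pi$. By continuity, the determinant over $\mathbf{I}[[\Gamma]]$ is non-zero at $(\pi,\psi)$.
\end{proof}

\subsection{Periods, and proof of Theorem \ref{thmB}}\label{sect:proofB}

We need only the easy half of the integral period relation. This is why $\rho$ need not be minimally ramified.

\begin{lemma}\label{lem:period}
If $p>k$, then $\Omega^+\Omega^-/\Omega_F^{\mathrm{can}}\in\cO$.
\end{lemma}

\begin{proof}
Localise the integral middle cohomology at $\bar\rho$, and work modulo torsion. The boundary does not contribute. As $p>k$, cup product gives a perfect Hecke-equivariant pairing between the two sign eigenspaces. Up to a unit, $\langle\phi^+,\phi^-\rangle$ is the Petersson norm divided by $\Omega^+\Omega^-$; see \cite[\S4]{Dim05}.

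Choose an integral class $x$ of sign $-$ with $\langle\phi^+,x\rangle=1$. Let $e_\pi$ be the idempotent of $\pi$ and $\eta_\pi$ the congruence number. Then $\eta_\pi e_\pi$ lies in the integral Hecke algebra, so $\eta_\pi e_\pi x\in\cO\phi^-$. Hence $\eta_\pi=\langle\phi^+,\eta_\pi e_\pi x\rangle$ is divisible by $\langle\phi^+,\phi^-\rangle$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Here $F_1=F$, and $\cP_0$ consists of the trivial character and one totally odd character. By Proposition \ref{prop:L}, we may give them the periods $\Omega^+$ and $\Omega^-$. So the element $\cL_K$ of \S\ref{sect:descent} has period $\Omega^+\Omega^-$. By Lemma \ref{lem:period} and Theorem \ref{thm:wan}, the quotient $\cA_K/\cL_K$ is integral. The second part of Proposition \ref{prop:descent} now gives $m=0$.
\end{proof}

\begin{remark}\label{rem:odd}
If $F_1/F$ is quadratic and $p>k$, the same proof gives $m=0$ whenever $(\Omega_F^{\mathrm{can}})^2/\Omega_{F_1}^{\mathrm{can}}$ is integral. The preprint \cite{LX} of Lv and Xie shows that this ratio is a unit under further hypotheses. In odd degree, these include that $\rho$ is minimally ramified and that some prime exactly divides $\fn$.
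\end{remark}

\subsection{Elliptic curves}\label{sect:ell}

\begin{proof}[Proof of Theorem \ref{thmC}]
The module $\HIw(F_\infty,T)$ has the same characteristic ideal as the Pontryagin dual of $\operatorname{Sel}_{p^\infty}(A/F_\infty)$. By Theorem \ref{thmB}, a generator of this ideal has the non-zero value
\[ \prod_{\fp\mid p}(1-\alpha_\fp^{-1})^2\cdot\frac{L(A,1)}{\Omega^+} \]
at the trivial character. So $\operatorname{Sel}_{p^\infty}(A/F)$ is finite, by Mazur's control theorem. We have $A(F)[p]=0$ by (BI). Hence \cite[Theorem 4.1]{Gre} shows that this value is a unit multiple of
\[ \prod_{\fp\mid p}\#A(\cO_F/\fp)^2\cdot\#\operatorname{Sel}_{p^\infty}(A/F)\cdot\prod_vc_v. \]
Since $\#A(\cO_F/\fp)\sim1-\alpha_\fp^{-1}$, the formula follows.
\end{proof}

\begin{thebibliography}{Dim13}

\bibitem[BDJ]{BDJ} D.~Barrera Salazar, M.~Dimitrov and A.~Jorza, \emph{$p$-adic $L$-functions of Hilbert cusp forms and the trivial zero conjecture}, J. Eur. Math. Soc. \textbf{24} (2022).

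\bibitem[BW]{BW} D.~Barrera Salazar and C.~Williams, \emph{$P$-adic $L$-functions for $\GL_2$}, Canad. J. Math. \textbf{71} (2019).

\bibitem[BH]{BH} J.~Bergdall and D.~Hansen, \emph{On $p$-adic $L$-functions for Hilbert modular forms}, Mem. Amer. Math. Soc. \textbf{298} (2024).

\bibitem[BCS]{BCS} A.~Burungale, F.~Castella and C.~Skinner, \emph{Base change and Iwasawa main conjectures for $\GL_2$}, arXiv:2405.00270.

\bibitem[CV]{CV} C.~Cornut and V.~Vatsal, \emph{Nontriviality of Rankin--Selberg $L$-functions and CM points}, in: $L$-functions and Galois representations, London Math. Soc. Lecture Note Ser. \textbf{320} (2007).

\bibitem[Dim05]{Dim05} M.~Dimitrov, \emph{Galois representations modulo $p$ and cohomology of Hilbert modular varieties}, Ann. Sci. \'Ecole Norm. Sup. \textbf{38} (2005).

\bibitem[Dim13]{Dim13} M.~Dimitrov, \emph{Automorphic symbols, $p$-adic $L$-functions and ordinary cohomology of Hilbert modular varieties}, Amer. J. Math. \textbf{135} (2013).

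\bibitem[Fuj]{Fuj} K.~Fujiwara, \emph{Deformation rings and Hecke algebras in the totally real case}, arXiv:math/0602606.

\bibitem[Gre]{Gre} R.~Greenberg, \emph{Iwasawa theory for elliptic curves}, Lecture Notes in Math. \textbf{1716} (1999).

\bibitem[HO]{HO} T.~Hara and T.~Ochiai, \emph{The cyclotomic Iwasawa main conjecture for Hilbert cusp forms with complex multiplication}, Kyoto J. Math. \textbf{58} (2018).

\bibitem[Hid88]{Hid88} H.~Hida, \emph{On $p$-adic Hecke algebras for $\GL_2$ over totally real fields}, Ann. of Math. \textbf{128} (1988).

\bibitem[Hid11]{Hid11} H.~Hida, \emph{Hecke fields of analytic families of modular forms}, J. Amer. Math. Soc. \textbf{24} (2011).

\bibitem[Kat]{Kat} K.~Kato, \emph{$p$-adic Hodge theory and values of zeta functions of modular forms}, Ast\'erisque \textbf{295} (2004).

\bibitem[KN]{KN} D.~Kriz and A.~Nordentoft, \emph{Horizontal $p$-adic $L$-functions}, arXiv:2310.20678.

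\bibitem[LZ]{LZ} D.~Loeffler and S.~L.~Zerbes, \emph{Iwasawa theory for quadratic Hilbert modular forms}, arXiv:2006.14491.

\bibitem[LX]{LX} Q.~Lv and B.~Xie, \emph{Comparison of canonical periods under base change}, arXiv:2512.08599.

\bibitem[Man]{Man} J.~Manoharmayum, \emph{A structure theorem for subgroups of $\GL_n$ over complete local Noetherian rings with large residual image}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem[MR]{MR} B.~Mazur and K.~Rubin, \emph{Kolyvagin systems}, Mem. Amer. Math. Soc. \textbf{168} (2004).

\bibitem[Mon]{Mon} P.~Monsky, \emph{On $p$-adic power series}, Math. Ann. \textbf{255} (1981).

\bibitem[Nek06]{Nek06} J.~Nekov\'a\v{r}, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Nek12]{Nek12} J.~Nekov\'a\v{r}, \emph{Level raising and anticyclotomic Selmer groups for Hilbert modular forms of weight two}, Canad. J. Math. \textbf{64} (2012).

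\bibitem[SU]{SU} C.~Skinner and E.~Urban, \emph{The Iwasawa main conjectures for $\GL_2$}, Invent. Math. \textbf{195} (2014).

\bibitem[Swe]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture and patched Euler systems in anticyclotomic Iwasawa theory}, arXiv:2012.11771.

\bibitem[Wan]{Wan} X.~Wan, \emph{The Iwasawa main conjecture for Hilbert modular forms}, Forum Math. Sigma \textbf{3} (2015), e18.

\bibitem[Wil]{Wil} A.~Wiles, \emph{On ordinary $\lambda$-adic representations associated to modular forms}, Invent. Math. \textbf{94} (1988).

\bibitem[Xu1]{Xu1} R.~Xu, \emph{Zeta elements for $p$-ordinary modular forms over imaginary quadratic fields and applications}, arXiv:2609.38558.

\bibitem[Xu2]{Xu2} R.~Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.

\end{thebibliography}

\end{document}
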